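\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\kk}{\mathsf{k}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Dp}{\mathcal{D}^{\mathsf{perf}}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\hA}{\widehat{\mathcal{A}}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\BC}{\mathbf{C}}
\newcommand{\BY}{\mathbf{Y}}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Hom}{\operatorname{\mathsf{Hom}}}
\newcommand{\RHom}{\operatorname{\mathsf{RHom}}}
\newcommand{\Sym}{\operatorname{\mathsf{Sym}}}
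\newcommand{\Spec}{\operatorname{\mathsf{Spec}}}
\newcommand{\Ker}{\operatorname{\mathsf{Ker}}}
\newcommand{\pr}{\mathsf{pr}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Homological Grassmannian Duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Kuznetsov's main theorem of Homological Projective Duality in two ways: the Lefschetz decomposition is replaced by an arbitrary semiorthogonal decomposition, and the projective space by an arbitrary Grassmannian. To a smooth projective variety $X\to\Gr(k,V)$ and any admissible subcategory of $\D^b(X)$ we attach a dual category over $\Gr(k,V^*)$. We prove that orthogonal sections of $X$ and of its dual have equivalent quotients by subcategories restricted from the ambient ones. Under a nilpotence condition the dual is smooth and proper, and under a bound on the order of nilpotence its dual is $\D^b(X)$. We also introduce Lefschetz decompositions with respect to a vector bundle, and show that for them the orthogonal sections share a semiorthogonal component.
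\end{abstract}

\maketitle

\section{Introduction}

Many of the known relations between derived categories of algebraic varieties come from Kuznetsov's Homological Projective Duality \cite{K1}. Its input is a smooth projective variety $X\to\PP(V)$ with a Lefschetz decomposition
\begin{equation}\label{lef}
\D^b(X)=\langle\CA_0,\CA_1(1),\dots,\CA_{m-1}(m-1)\rangle,\qquad \CA_0\supset\CA_1\supset\dots\supset\CA_{m-1},
\end{equation}
and its output is a dual $Y\to\PP(V^*)$. The main theorem \cite[Theorem~1.1]{K1} compares the sections $X_L$ and $Y_L$ by orthogonal linear subspaces. Their derived categories have a common semiorthogonal component $\CC_L$, and the other components are restricted from $X$ and $Y$.

Several hypotheses of this theorem have since been removed. Rennemo \cite{R} allows quotient stacks and base points. Perry \cite{P} allows noncommutative $X$ and $Y$, general base schemes and non-transverse sections. Jiang--Leung--Xie \cite{JLX} and Kuznetsov--Perry \cite{KP} replace the linear subspaces by a second dual pair. In all these results the ambient space is a projective space or bundle, and the decomposition has the shape~\eqref{lef}. We consider the following question:
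$$
\parbox{0.8\textwidth}{\em What becomes of the main theorem if $\CO_X(1)$ is replaced by a globally generated bundle of any rank, and \eqref{lef} by any semiorthogonal decomposition?}\leqno{(\dagger)}
$$

Let $X\to\Gr(k,V)$ be a smooth projective variety, $N=\dim V$, and let $\CA\subset\D^b(X)$ be an admissible subcategory. Write $U$ and $K$ for the tautological subbundles on $\Gr(k,V)$ and $\Gr(k,V^*)$. Let $H\subset X\times\Gr(k,V^*)$ be the zero locus of $K\to U^*$. For a subspace $L\subset V^*$ take the derived fiber products
$$
X_L=X\times_{\Gr(k,V)}\Gr(k,L^\perp),\qquad H_L=H\times_{\Gr(k,V^*)}\Gr(k,L),
$$
and put
$$
\CY_L=\Dp(H_L)\,\big/\,\bigl({}^\perp\CA\boxtimes\D^b(\Gr(k,L))\bigr).
$$
Here and below quotients are idempotent completed Verdier quotients, and restriction functors are omitted from the notation. We call $\CY=\CY_{V^*}$ the {\sf dual} of $X$ with respect to $\CA$. The category $\CY_L$ is its base change to $\Gr(k,L)$. For $k=1$ and $\CA=\CA_0$ it is Kuznetsov's dual.

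The role of the trivial components is played by two descending chains of subcategories $\CN_r\subset\D^b(X)$ and $\CN^\natural_s\subset\CY$, which do not depend on $L$. The category $\CN^\natural_s$ is generated by
$$
\CA\otimes\Sigma^{\lambda'}(U^\perp/K)^*,\qquad\lambda_1>s-k,
$$
where $\lambda$ runs over Young diagrams with at most $k$ rows and $\lambda'$ is the transposed diagram. The category $\CN_r$ is the left orthogonal to the objects whose canonical resolution by the categories $\CA\otimes\Sigma^\lambda U$ converges and involves only $\lambda_1\le r-k$ (definition~\ref{defN}). For $k=1$ it is given by a recursion: $\CN_0=\D^b(X)$, and $\CN_{r+1}$ is generated by the right mutation of $\CN_r(-1)$ through $\CA$.

\begin{theorem}\label{A}
Let $\CA\subset\D^b(X)$ be any admissible subcategory.

\noindent$(i)$ For every subspace $L\subset V^*$ of dimension $r$ there is an equivalence
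$$
\Dp(X_L)/\CN_r\;\cong\;\CY_L/\CN^\natural_{N-r}.
$$

\noindent$(ii)$ If $\CN_m=0$ for some $m$, then $\CY$ is an admissible subcategory of $\D^b(H)$, and $\Dp(X_L)$ is a semiorthogonal component of $\CY_L$ whenever $r\ge m$.

\noindent$(iii)$ If $\CN_{N-k}=0$, then there is an admissible subcategory $\CB\subset\CY$ equivalent to $\CA$ such that the dual of $H\to\Gr(k,V^*)$ with respect to $\CB$ is $\D^b(X)$.
\end{theorem}

For a decomposition~\eqref{lef} the recursion gives $\CN_r=\langle\CA_r(1),\dots,\CA_{m-1}(m-r)\rangle$, and both sides of $(i)$ are Kuznetsov's category $\CC_L$ (section~\ref{rankone}). For general $\CA$ the quotients in $(i)$ cannot be replaced by semiorthogonal complements, even if $k=1$ and $\CN_3=0$ (section~\ref{nosplit}). The hypothesis of $(ii)$ holds for $k=1$ whenever ${}^\perp\CA$ is generated by a semiorthogonal collection that restricts to one on hyperplane sections (section~\ref{restricts}). We also prove a version of $(i)$ for fiber products of two varieties over $\Gr(k,V)$ (corollary~\ref{nonlinear}).

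To get semiorthogonal decompositions in all codimensions $r\ge k$ we introduce {\sf Lefschetz decompositions with respect to $U$}. These are decompositions of $\D^b(X)$ with components $\CA_\lambda\otimes\Sigma^\lambda U$, where $\CA_\lambda$ decreases as $\lambda$ grows (definition~\ref{defLef}). For example, Kapranov's collection induces one on every smooth complete intersection of small degree in $\Gr(k,V)$. Let $X_L^{(a)}\subset\Gr_X(a,U)$ be the derived locus of $a$-planes annihilated by $L$. Thus $X_L^{(k)}=X_L$ and $X_L^{(0)}=X$.

\begin{theorem}\label{B}
Given a Lefschetz decomposition of $\D^b(X)$ with respect to $U$, let $\CA$ be generated by its components with $\lambda_k<k$. Then $\CN_m=0$ for $m=k+\max\{\lambda_1\mid\CA_\lambda\ne0\}$. For every $L\subset V^*$ of dimension $r\ge k$ there are semiorthogonal decompositions
$$
\Dp(X_L)=\bigl\langle\{i^!(\CA_\lambda\otimes\Sigma^\lambda U)\}_{\lambda_k\ge r},\ \CC_L\bigr\rangle,\qquad
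\CY_L=\langle\CC_L,\CR_L\rangle,
$$
where $i:X_L\to X$ is the embedding. The category $\CR_L$ is a semiorthogonal component of a category glued from $\binom{r-k}{n}$ copies of $\Dp(X_L^{(k-n)})$, $1\le n\le k$. If $k=1$ or $r\ge m$, then $\CR_L$ is generated by the restriction of $\CN^\natural_{N-r}$.
\end{theorem}

For $k\ge2$ the two theorems are complementary, since $\CN_r$ may be larger than the trivial part in theorem~\ref{B}. We do not know whether $\CR_L$ is generated by restrictions from $\CY$ when $k\ge2$ and $k<r<m$. We also do not construct a dual Lefschetz decomposition for $k\ge2$.

Our method owes much to earlier work. Rennemo \cite{R}, following \cite{BDFIK}, realized $\CC_L$ as the intersection of two windows on the total space of $\CO_X(-1)$, and he built one of the windows from the decomposition~\eqref{lef}. We define that window by a saturation condition, as in Orlov's treatment of graded rings \cite{Or}. The main observation is that this condition needs no Lefschetz decomposition and can be tested on either ambient space. Cutting a category out of a resolved cone by a condition on the zero section is an idea from \cite{K2}. Kapranov's collection is used as a window in \cite{DS}, and the comparison of $X_L$ with $H_L$ underlies \cite{Th,JLX}. The case $\CA=\D^b(X)$ is part of the Quot formula of Jiang and Toda \cite{J,To}. We use that formula only to describe $\CR_L$.

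The paper is organized as follows. Section~2 collects standard facts, and section~3 introduces polynomial modules. In section~4 we describe the derived category of $H_L$ by such modules. In section~5 we prove theorem~\ref{A}$(i)$, and in section~6 its other parts and consequences. Theorem~\ref{B} is proved in section~7. Section~8 contains examples.

\section{Preliminaries}

\subsection{Notation}
We work over an algebraically closed field $\kk$ of characteristic zero. Functors, fiber products and zero loci are derived. We write $\D(T)$ for the unbounded derived category of quasicoherent sheaves on $T$, with its standard enhancement. Its compact objects form the category $\Dp(T)$ of perfect complexes, which equals $\D^b(T)$ when $T$ is smooth. The right adjoint of a functor $\Phi$ is denoted by $\Phi^!$. A two-term complex $[F\to G]$ has $G$ in degree $0$.

\subsection{Quotients}
For a set $\CN$ of compact objects in a compactly generated category $\CT$, let $\widehat\CN$ be the localizing subcategory generated by $\CN$. Let $\CT^c/\CN$ be the idempotent completion of the quotient of the category of compact objects by the thick subcategory generated by $\CN$.

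\begin{lemma}[\cite{N}]\label{neeman}
There is a semiorthogonal decomposition $\CT=\langle\widehat\CN^\perp,\widehat\CN\rangle$. The compact objects in $\widehat\CN$ form the thick subcategory generated by $\CN$. The category $\widehat\CN^\perp$ is compactly generated, and its category of compact objects is $\CT^c/\CN$.
\end{lemma}

If $Z$ is smooth and projective, every semiorthogonal component $\CA$ of $\D^b(Z)$ is saturated. Hence it is admissible in any $\mathsf{Ext}$-finite category containing it \cite{BK,BV}. The orthogonals $\CA^\perp$ and ${}^\perp\CA$ are taken in $\D^b(Z)$. The category $\hA$ is the right orthogonal to ${}^\perp\CA$ in $\D(Z)$. So both $\hA$ and $\hA^\perp$ are closed under sums and products.

\subsection{Schur functors}
The letters $\kappa,\tau$ denote dominant weights of $\GL_k$, and $\lambda,\mu,\rho$ denote Young diagrams with at most $k$ rows. If $\Sigma^\tau$ is a summand of $\Sigma^\lambda\otimes\Sigma^\kappa$, then the Weyl inequalities hold:
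\begin{equation}\label{weyl}
\tau_{a+b-1}\le\lambda_a+\kappa_b,\qquad \tau_a\ge\lambda_a+\kappa_k.
\end{equation}

\begin{lemma}[Bott, Kapranov \cite{Ka}]\label{kap}
Let $W$ be a vector bundle of rank $w\ge k$ on $T$. Let $p:\Gr_T(k,W)\to T$ be the Grassmann bundle, with tautological subbundle $U$.

\noindent$(i)$ The object $p_*\Sigma^\kappa U^*$ is $\Sigma^\kappa W^*$ if $\kappa_k\ge0$, and is zero if $k-w\le\kappa_k<0$.

\noindent$(ii)$ Each of the families $\{\Sigma^\lambda U\}$, $\{\Sigma^\lambda U^*\}$, $\{\Sigma^{\lambda'}(W/U)\}$, with $\lambda_1\le w-k$, generates $\Dp(\Gr_T(k,W))$ over $\Dp(T)$.

\noindent$(iii)$ If $T$ is a point, the first family consists of exceptional bundles, and $\RHom(\Sigma^\lambda U,\Sigma^\mu U)=0$ for its members unless $\mu\subset\lambda$.
\end{lemma}

\section{Polynomial modules}

Fix a vector space $S$ of dimension $k$, and let $\GL(S)$ act trivially on a variety $T$. An equivariant complex on $T$ is a sum $M=\bigoplus_\kappa M_\kappa\otimes\Sigma^\kappa S$ with {\sf components} $M_\kappa\in\D(T)$. It is graded by the {\sf degree} $|\kappa|$. We call $M$ {\sf polynomial} if $M_\kappa=0$ for $\kappa_k<0$. A polynomial complex has {\sf width} $\le c$ if $M_\lambda=0$ for $\lambda_1>c$. For $c<0$ this means $M=0$. By~\eqref{weyl} the width is subadditive under tensor products.

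Let $C$ be a bounded complex of vector bundles and $P=\Sym(S\otimes C)$. Denote by $\CM(P)$ the derived category of polynomial equivariant dg $P$-modules. Sums and products in $\CM(P)$ are computed componentwise. A module is {\sf trivial} if $P$ acts through the augmentation. A module of finite width is, by the degree filtration, a finite extension of the trivial modules $M_\lambda\otimes\Sigma^\lambda S$. For a vector bundle $W$ the Cauchy formulas read
$$
\Sym(S\otimes W)_\lambda=\Sigma^\lambda W,\qquad \Sym(S\otimes W[1])_\lambda=\Sigma^{\lambda'}W[|\lambda|].
$$

\begin{lemma}\label{cells}
Every $M\in\CM(P)$ is the colimit of a functorial sequence $0=M^{(-1)}\to M^{(0)}\to M^{(1)}\to\cdots$ whose $n$-th factor is the free module on the degree $n$ part of $M\otimes_P\CO_T$. In particular, $M\otimes_P\CO_T=0$ implies $M=0$.
\end{lemma}
\begin{proof}
Suppose that the cone $M'$ of $M^{(n-1)}\to M$ vanishes in degrees less than $n$. Let $M''$ be the cone of $P\otimes M'_n\to M'$, and let $M^{(n)}$ be the fiber of $M\to M''$. Then $M''$ vanishes in degrees at most $n$, so the sequence converges to $M$. Tensoring it with $\CO_T$ identifies $M'_n$ with the degree $n$ part of $M\otimes_P\CO_T$.
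\end{proof}

Now let $P=\Sym(S\otimes W^*)$ for a vector bundle $W$ of rank $w$. Then $\Spec P=\Hom(S,W)$, and the locus of injective maps modulo $\GL(S)$ is $\Gr_T(k,W)$. Restriction to this locus is a functor $j^*:\CM(P)\to\D(\Gr_T(k,W))$ with
$$
j^*(P\otimes F\otimes\Sigma^\lambda S)=p^*F\otimes\Sigma^\lambda U.
$$
The pushforward $j_*G$ has components $p_*(G\otimes\Sigma^\kappa U^*)$. Its polynomial part $\Gamma G$ is a submodule, and $\Gamma$ is right adjoint to $j^*$.

\begin{lemma}\label{sat}
The unit $M\to\Gamma j^*M$ is an isomorphism if and only if $M\otimes_P\CO_T$ has width $\le w-k$. The counit $j^*\Gamma\to\mathsf{id}$ is an isomorphism.
\end{lemma}
\begin{proof}
If $w<k$, the Grassmannian is empty and both conditions mean $M=0$. Let $w\ge k$. For $M=P\otimes F\otimes\Sigma^\lambda S$ the cone of the unit is the polynomial part of
$$
F\otimes\Sigma^\lambda S\otimes\bigoplus_{\kappa_k<0}p_*\Sigma^\kappa U^*\otimes\Sigma^\kappa S.
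$$
By~\eqref{weyl} only the weights with $\kappa_k\ge-\lambda_1$ contribute. So the cone vanishes for $\lambda_1\le w-k$ by lemma~\ref{kap}$(i)$. By lemma~\ref{cells} the unit is then an isomorphism on the whole subcategory defined by the width condition. Thus $j^*$ is fully faithful on this subcategory. Its image is closed under sums, so it is everything by lemma~\ref{kap}$(ii)$. Therefore $\Gamma$ is the inverse equivalence, and both claims follow.
\end{proof}

\section{Universal zero locus}

In sections~4 and~5 we work in a setting slightly more general than that of the introduction. Let $Z$ be a smooth projective variety and $E\subset V\otimes\CO_Z$ a subbundle of any rank. Put
$$
X=\Gr_Z(k,E)\to\Gr(k,V),\qquad H=\Gr_Z(k,E^\perp)\to\Gr(k,V^*).
$$
The introduction describes the case $Z=X$, $E=U$. We also let $L$ vary in a family. Thus $f:Z\to B$ is a morphism to a smooth projective variety, and $L\subset V^*\otimes\CO_B$ is a subbundle of rank $r$. Products and Grassmannians are taken over $B$, and $s=N-r$. The base $B$ will be a point except in section~\ref{dual}.

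Define $X_L$ and $H_L$ as in the introduction. Then $H_L$ is the zero locus of $K\to E^*$ on $Z\times\Gr(k,L)$. Denote the natural maps by
$$
i:X_L\to X,\quad \iota:H_L\to H,\quad \eps:H_L\to Z\times\Gr(k,L),\quad \varpi:Z\times\Gr(k,L)\to Z,
$$
and the projections of $H_L$ and $H$ to $Z$ by $\pi$.

Consider the sheaves of dg algebras on $Z$
$$
R=\Sym(S\otimes E^*)\ \subset\ R_L=\Sym(S\otimes[L\to E^*])\ \subset\ R_{V^*}.
$$
Put $\CM_L=\CM(R_L)$, so that $\CM_0=\CM(R)$. For $M\in\CM_L$ put
$$
t(M)=M\otimes_R\CO_Z,\qquad u(M)=M\otimes_{R_L}R_{V^*}.
$$
The complex $t(M)$ is a module over $\Sym(S\otimes L[1])$. It is computed by the Koszul complex $M\otimes\Lambda^\bullet(S\otimes E^*)$.

On $H_L$ the map $L\to E^*$ factors canonically through $L/K$. So we can define
$$
\Xi:\D(H_L)\to\CM_L,\qquad \Xi G=\pi_*\bigl(G\otimes\Sym(S\otimes[L/K\to E^*])\bigr).
$$
This functor commutes with sums, so it has a right adjoint $\Xi^!$.

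\begin{proposition}\label{xi}
$(i)$ We have
$$
t(\Xi G)_\lambda\cong\pi_*\bigl(G\otimes\Sigma^{\lambda'}(L/K)\bigr)[|\lambda|],\qquad
u(\Xi G)_\lambda\cong\pi_*\bigl(\iota_*G\otimes\Sigma^{\lambda'}(E^\perp/K)\bigr)[|\lambda|].
$$

\noindent$(ii)$ The functor $\Xi^!$ takes a trivial module $F\otimes\Sigma^\mu S$ to a shift of $\pi^!F\otimes\Sigma^\mu K^*$.

\noindent$(iii)$ If $t(M)$ has finite width, then $\eps_*\Xi^!M$ is a finite extension of shifts of the objects $\varpi^!t(M)_\lambda\otimes\Sigma^\lambda K^*$.

\noindent$(iv)$ The functor $\Xi$ is fully faithful. Its image consists of all $M$ such that $t(M)$ has width $\le r-k$.
\end{proposition}
\begin{proof}
The functors $t$, $u$ and $-\otimes_{R_L}\CO_Z$ take the algebra $\Sym(S\otimes[L/K\to E^*])$ to
$$
\Sym(S\otimes(L/K)[1]),\qquad\Sym(S\otimes(E^\perp/K)[1]),\qquad\Sym(S\otimes K[2])
$$
respectively. The first two formulas give $(i)$ by the projection formula. The third gives
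$$
\Hom(\Xi G,F\otimes\Sigma^\mu S)=\Hom(\pi_*(G\otimes\Sigma^\mu K)[2|\mu|],F),
$$
which is $(ii)$.

By $(i)$ and lemma~\ref{kap}$(ii)$ the functor $\Xi$ is conservative, and $t(\Xi G)$ has width $\le r-k$. So for $(iv)$ it suffices to show that the counit $\Xi\Xi^!M\to M$ is an isomorphism when $t(M)$ has width $\le r-k$. The unit is then an isomorphism by the triangle identity. We prove this claim and $(iii)$ in three steps.

\smallskip
{\em Step 1: Koszul duality.} Put $Q=\Sym(S^*\otimes[E\to L^*])$. Let $\CM'$ be the derived category of equivariant dg $Q$-modules that are polynomial in $S$. For $M'\in\CM'$ shift the degree $n$ part of $M'$ by $[2n]$, and let $\Omega M'$ be the tensor product of the result with $R_L$, equipped with the Koszul differential. Covariant linear Koszul duality \cite[\S1]{MR} says that this construction is an equivalence between derived categories of graded modules with degrees bounded below. Its inverse is the tensor product with the graded dual of $Q$, again with the Koszul differential. Both functors and their adjunction maps are $\GL(S)$-equivariant and preserve polynomial modules. Hence $\Omega:\CM'\to\CM_L$ is an equivalence.

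The derived scheme $\Spec Q$ is the locus in $\Hom(S^*,L)$ where the composition $S^*\to L\to E^*$ vanishes. Its open subset of injective maps modulo $\GL(S)$ is $H_L$. The pushforward $j'_*G$ from this subset has components $\pi_*(G\otimes\Sigma^\kappa K)$. The components with $\kappa_k<0$ form a $Q$-submodule. Let $\Delta G\in\CM'$ be the quotient by it. Passing to this quotient is left adjoint to the inclusion of $\CM'$ into all equivariant modules. So $\Delta^!$ is the restriction to $\CM'$ of the right adjoint of $j'_*$.

We claim that $\Xi\cong\Omega\Delta$. The algebra of functions on the frame bundle of $K$ is $\bigoplus_\kappa\Sigma^\kappa K\otimes\Sigma^\kappa S$. Multiplication followed by projection to invariants identifies its polynomial quotient with the graded dual of the subalgebra $\Sym(S^*\otimes K^*)$. This dual is $\Sym(S\otimes K)$, on which $S^*\otimes K^*$ acts by derivations. Represent $\CO_{H_L}$ by the Koszul algebra on $K\otimes E$, and let $h$ be the tautological null-homotopy of $K\to E^*$. Then $\Delta G=\pi_*(G\otimes\Sym(S\otimes K))$, and the generators $S^*\otimes L^*$ and $S^*\otimes E$ of $Q$ act by derivations through $K\to L$ and through $h$. Hence
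$$
\Omega\Delta G=\pi_*\bigl(G\otimes\Sym(S\otimes C)\bigr),
$$
where $C$ is the twisted complex $K\to L\to E^*$ in degrees $-2,-1,0$, with the homotopy $h$. This complex represents $[L/K\to E^*]$, which proves the claim.

\smallskip
{\em Step 2: reduction to $E=0$.} Mark by a superscript $0$ the same constructions for $E=0$. Thus $H_L^0=Z\times\Gr(k,L)$ and $Q^0=\Sym(S^*\otimes L^*)\subset Q$. Let $\mathsf{res}$ be the restriction of scalars from $Q$ to $Q^0$. By construction
$$
t\,\Omega\cong\Omega^0\,\mathsf{res},\qquad\mathsf{res}\,\Delta\cong\Delta^0\eps_*.
$$
The second isomorphism induces a morphism $\eps_*\Delta^!\to(\Delta^0)^!\,\mathsf{res}$ compatible with the counits. It is obtained by passing to right adjoints in the base change isomorphism $Q\otimes_{Q^0}j^{\prime0}_*(-)\cong j'_*\eps^*(-)$, so it is invertible. Therefore
$$
\eps_*\Xi^!\cong(\Xi^0)^!\,t,
$$
and $t$ takes the counit of $\Xi$ at $M$ to the counit of $\Xi^0$ at $t(M)$. A module $t(M)$ of finite width is a finite extension of trivial modules, so $(iii)$ follows from $(ii)$ for $E=0$. Since $t$ is conservative, it remains to check the counit for $E=0$ and a trivial module $M=F\otimes\Sigma^\lambda S$ with $\lambda_1\le r-k$.

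\smallskip
{\em Step 3: the case $E=0$.} Up to a shift, $\Omega^{-1}M$ is the tensor product of $F$ with the graded dual of the free module $Q\otimes\Sigma^\lambda S^*$. The module $\Delta\Delta^!\Omega^{-1}M$ has components $\pi_*(\pi^!F\otimes\Sigma^\lambda K^*\otimes\Sigma^\mu K)$, and the counit is the map of $Q$-modules given by the trace for $\mu=\lambda$. By Serre duality it is the tensor product of $F$ with the graded dual of the unit
$$
Q\otimes\Sigma^\lambda S^*\to\Gamma(\Sigma^\lambda K).
$$
This unit is an isomorphism by lemma~\ref{sat}, applied to $S^*$ and $L$.
\end{proof}

The derived scheme $\Spec R_L$ is the locus in $\Hom(S,E)$ where $S\to E\to L^*$ vanishes. Its open subset of injective maps modulo $\GL(S)$ is $X_L$. As in section~3 we get adjoint functors $j^*:\CM_L\to\D(X_L)$ and $\Gamma:\D(X_L)\to\CM_L$. The forgetful functor $\CM_L\to\CM_0$ and the functor $i_*$ commute with $j^*$, with $\Gamma$, and with their unit and counit. Put
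$$
\Psi_L=j^*\Xi:\D(H_L)\to\D(X_L).
$$
If $E=U$, the zero locus of $L/K\to U^*$ in $H_L$ is $q:X_L\times\Gr(k,L)\to H_L$. Restricting the definition of $\Xi$ to the locus where $S\cong U$ gives
\begin{equation}\label{psi}
\Psi_L\cong\pr_*q^*,\qquad\pr:X_L\times\Gr(k,L)\to X_L.
\end{equation}
In this case both $\Psi_L$ and $\Psi_L^!=q_*\pr^!$ preserve perfect complexes.

\section{Homological Grassmannian duality}

Let $\CA\subset\D^b(Z)$ be an admissible subcategory stable under tensoring with $f^*\D^b(B)$. Put
$$
\BY_L=\{G\in\D(H_L)\mid\pi_*(G\otimes F)\in\hA\ \text{ for all }F\in\D^b(\Gr(k,L))\},\qquad\BY=\BY_{V^*}.
$$
This is the right orthogonal to the restriction of ${}^\perp\CA\boxtimes\D^b(\Gr(k,L))$. By lemma~\ref{neeman} its category of compact objects is the quotient $\CY_L$ defined as in the introduction. Let $\Phi_L$ be the restriction of $\Psi_L$ to $\BY_L$.

\subsection{Canonical resolutions}
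Consider the subcategories
$$
\CM_L^\CA=\{M\in\CM_L\mid t(M)_\lambda\in\hA\text{ for all }\lambda\},\qquad
\CM_L^\perp=\{M\in\CM_L\mid M_\lambda\in\hA^\perp\text{ for all }\lambda\}.
$$

\begin{lemma}\label{sod}
There is a semiorthogonal decomposition $\CM_L=\langle\CM_L^\perp,\CM_L^\CA\rangle$. The corresponding triangle
$$
\gamma M\to M\to\nu M,\qquad\gamma M\in\CM_L^\CA,\quad\nu M\in\CM_L^\perp,
$$
commutes with sums, with products, with tensoring by $\Sigma^\mu S$, and with the forgetful functor $\CM_L\to\CM_0$. If all components of $M$ lie in $\D^b(Z)$, then so do those of $\nu M$ and $t(\gamma M)$.
\end{lemma}
\begin{proof}
Apply lemma~\ref{cells} to the $\Sym(S\otimes L[1])$-module $t(M)$. Induction on the degree shows that $M\in\CM_L^\CA$ if and only if the components of $M\otimes_{R_L}\CO_Z$ lie in $\hA$. By lemma~\ref{cells} for $R_L$, the category $\CM_L^\CA$ is therefore generated by the compact objects $R_L\otimes A\otimes\Sigma^\lambda S$ with $A\in\CA$. Their right orthogonal is $\CM_L^\perp$, so lemma~\ref{neeman} gives the decomposition. Each of the four operations preserves both subcategories, hence commutes with the triangle.

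The last claim is proved by induction on the degree $n$. By the Koszul complex, the cone $C$ of $(\nu M)_n\to t(\nu M)_n$ is built from parts of $\nu M$ of lower degree. So $C$ is bounded and coherent, and so is the fiber $F$ of $t(M)_n\to C$. The triangle $t(\gamma M)_n\to F\to(\nu M)_n$ is the decomposition of $F$ with respect to $\langle\hA^\perp,\hA\rangle$. Its terms are bounded and coherent because $\CA$ is admissible.
\end{proof}

By proposition~\ref{xi}$(i)$ and lemma~\ref{kap}$(ii)$ we have
\begin{equation}\label{YM}
G\in\BY_L\iff\Xi G\in\CM_L^\CA.
\end{equation}
By adjunction and by proposition~\ref{xi}$(iii)$ we get
\begin{equation}\label{adj}
\Xi^!(\CM_L^\perp)\subset\BY_L^\perp,\qquad\Xi^!M\in\BY_L\ \text{ if $M\in\CM_L^\CA$ and $t(M)$ has finite width.}
\end{equation}

Let $F\in\D(X)$. By lemma~\ref{cells} the object $j^*\gamma\Gamma F$ is filtered by the objects $t(\gamma\Gamma F)_\lambda\otimes\Sigma^\lambda U$, whose first factors lie in $\hA$. We call the counit $j^*\gamma\Gamma F\to F$ the {\sf canonical resolution} of $F$. Its cone is $j^*\nu\Gamma F$.

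\begin{definition}\label{defN}
Let $\CK_r\subset\D(X)$ consist of all $F$ such that $t(\gamma\Gamma F)$ has width $\le r-k$ and $j^*\gamma\Gamma F\to F$ is an isomorphism. Put $\CN_r={}^\perp\CK_r\cap\D^b(X)$. Let $\CN^\natural_s\subset\D^b(H)$ be generated by the objects $\pi^*A\otimes\Sigma^{\lambda'}(E^\perp/K)^*$ with $A\in\CA$ and $\lambda_1>s-k$. We use the same symbol for its image in $\CY$.
\end{definition}

\begin{lemma}\label{compact}
We have $\CK_r=\widehat\CN_r^\perp$.
\end{lemma}
\begin{proof}
For $r<k$ both sides are zero. Let $r\ge k$ and $n=k(r-k)$. If $t(M)$ has width $\le r-k$, then $M=M^{(n)}$. So $\CK_r$ is the common kernel of the functors
$$
F\mapsto t(\gamma\Gamma F)_\lambda\quad(\lambda_1>r-k),\qquad F\mapsto\mathsf{Cone}\bigl(j^*(\gamma\Gamma F)^{(n)}\to F\bigr).
$$
The functors $\Gamma$, $\gamma$, $t$ and the pullback along the smooth projective map $X\to Z$ commute with sums and products. Hence so do the displayed functors. They therefore have left adjoints, and these preserve compact objects. Thus $\CK_r$ is the right orthogonal to a set of compact objects, which necessarily lie in $\CN_r$.
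\end{proof}

\subsection{Proof of the main theorem}
Consider the categories
$$
\BC_L=\{F\in\D(X_L)\mid i_*F\in\CK_r\},\qquad
\BC_L^\natural=\{G\in\BY_L\mid\RHom(\CN_s^\natural,\iota_*G)=0\}.
$$

\begin{theorem}\label{main}
The functor $\Phi_L$ restricts to an equivalence $\BC^\natural_L\cong\BC_L$. It identifies the complexes with bounded coherent cohomology on the two sides. On compact objects it gives an equivalence
$$
\CY_L/\CN_s^\natural\cong\Dp(X_L)/\CN_r.
$$
\end{theorem}
\begin{proof}
Let $\mathbf W\subset\CM_L^\CA$ consist of the modules $M$ such that
\begin{itemize}
\item[(a)] $t(M)$ has width $\le r-k$;
\item[(b)] the cone of $M\to\Gamma j^*M$ lies in $\CM_L^\perp$.
\end{itemize}
We show that $j^*:\mathbf W\to\BC_L$ and $\Xi:\BC_L^\natural\to\mathbf W$ are equivalences.

The functor $j^*:\CM_L^\CA\to\D(X_L)$ has right adjoint $\gamma\Gamma$. Condition (b) says that the unit of this adjunction is an isomorphism at $M$. Hence $j^*$ identifies $\mathbf W$ with the category of all $F\in\D(X_L)$ such that the counit $j^*\gamma\Gamma F\to F$ is an isomorphism and $t(\gamma\Gamma F)$ has width $\le r-k$. The functors $j^*$, $\Gamma$, $\gamma$ commute with the forgetful functor and with $i_*$, and $i_*$ is conservative. So these two conditions mean exactly that $i_*F\in\CK_r$. Thus $j^*:\mathbf W\cong\BC_L$.

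Next we restate (b). Put $P=\Sym(S\otimes[L\to V^*])$. This algebra on $B$ is quasiisomorphic to $\Sym(S\otimes(L^\perp)^*)$. It maps to $R_L$, and $u(M)=M\otimes_P\CO_B$. For $A\in\CA$ consider the functor
$$
h_A=f_*(A^\vee\otimes-):\CM_L\to\CM(P).
$$
A module lies in $\CM_L^\perp$ if and only if it is killed by all $h_A$. Since $E$ is a subbundle of $V\otimes\CO_Z$, the locus of injective maps in $\Spec R_L$ is the preimage of the locus of injective maps in $\Spec P=\Hom(S,L^\perp)$. By the projection formula, $h_A$ therefore takes the unit $M\to\Gamma j^*M$ to the unit $h_AM\to\Gamma j^*h_AM$ for $\Gr(k,L^\perp)$. Moreover, $h_AM\otimes_P\CO_B=h_A(u(M))$. So by lemma~\ref{sat} condition (b) is equivalent to
\begin{itemize}
\item[(b$'$)] $u(M)_\lambda\in\hA^\perp$ for all $\lambda$ with $\lambda_1>s-k$.
\end{itemize}
By proposition~\ref{xi}$(iv)$ and~\eqref{YM}, the functor $\Xi$ identifies $\BY_L$ with the category of modules in $\CM_L^\CA$ that satisfy (a). By proposition~\ref{xi}$(i)$, condition (b$'$) for $\Xi G$ means that $G\in\BC_L^\natural$. Thus $\Xi:\BC_L^\natural\cong\mathbf W$.

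Let $G$, $M$ and $F$ correspond to each other. If $G$ is bounded and coherent, then so is $t(M)$, and hence so is $i_*F$ by lemma~\ref{cells}. If $F$ is bounded and coherent, then so is $t(M)$ by lemma~\ref{sod}, and hence so is $\eps_*G$ by proposition~\ref{xi}$(iii)$.

Finally, $\BC_L$ is the right orthogonal to $i^*\CN_r$ by lemma~\ref{compact}, and $\BC^\natural_L$ is the right orthogonal to $\iota^*\CN^\natural_s$ in $\BY_L$. So the last claim follows from lemma~\ref{neeman}.
\end{proof}

This proves theorem~\ref{A}$(i)$. For $G\in\BY_L$ we have $\Hom(\Phi_LG,F)=\Hom(\Xi G,\gamma\Gamma F)$. Hence the inverse equivalence $\BC_L\to\BC_L^\natural$ is the restriction of $\Phi_L^!$.

\begin{corollary}\label{kernel}
If the image of $\Phi_L$ lies in $\BC_L$, then $\Ker\Phi_L$ is generated by the image of $\CN_s^\natural$ in $\CY_L$.
\end{corollary}
\begin{proof}
The inclusion of $\BC_L$ commutes with sums, so it has a right adjoint. By assumption $\Phi_L^!$ factors through this adjoint, so its image is $\BC_L^\natural$. Hence $\Ker\Phi_L$ is the left orthogonal to $\BC^\natural_L$ in $\BY_L$, and lemma~\ref{neeman} applies.
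\end{proof}

\section{Properties of homological Grassmannian duality}

From now on $Z=X$, $E=U$ and $B$ is a point, unless stated otherwise. Then $\Gamma F=R\otimes F$ for $F\in\D(X)$.

\subsection{Rank one}\label{rankone}
Let $k=1$, so that $U=\CO_X(-1)$. Let $\mathsf L_\CA$ and $\mathsf R_\CA$ be the left and right mutation functors through $\hA$. They come with morphisms $\mathsf R_\CA F\to F\to\mathsf L_\CA F$ whose cones lie in $\hA$.

\begin{proposition}\label{rec}
We have $\CN_0=\D^b(X)$, and $\CN_{r+1}$ is the thick subcategory generated by $\mathsf R_\CA(\CN_r(-1))$.
\end{proposition}
\begin{proof}
Put $T=\nu\Gamma F$. The object $t(T)_n$ is the cone of $T_{n-1}(1)\to T_n$, and $t(\Gamma F)=F$ is concentrated in degree $0$. The triangle $t(\gamma\Gamma F)\to F\to t(T)$ therefore shows that
$$
T_0=\mathsf L_\CA F,\qquad T_n=\mathsf L_\CA(T_{n-1}(1)).
$$
Also $j^*T$ is the colimit of the objects $T_n(-n)$. Let $r\ge1$. Then $F\in\CK_r$ if and only if the maps $T_{n-1}(1)\to T_n$ are isomorphisms for $n\ge r$ and this colimit vanishes. This is equivalent to $T_{r-1}=0$. Since $\mathsf R_\CA$ is left adjoint to $\mathsf L_\CA$, the claim follows from lemma~\ref{neeman}.
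\end{proof}

Suppose that $\CA=\CA_0$ is the first component of a Lefschetz decomposition~\eqref{lef}. By induction
$$
\CN_r=\langle\CA_r(1),\dots,\CA_{m-1}(m-r)\rangle,
$$
which is the trivial part of $X_L$ in \cite[Theorem~1.1]{K1}. By~\eqref{psi} the functor $\Phi_L$ is the one used in that theorem. For $G\in\BY_L$ the object $i_*\Phi_LG$ is an extension of objects of $\hA(-n)$ with $0\le n\le r-1$, and these are right orthogonal to $\CN_r$. By corollary~\ref{kernel} the category $\CN_s^\natural$ generates $\Ker\Phi_L$, which is the trivial part of $Y_L$ in that theorem. So in this case theorem~\ref{main} is Kuznetsov's equivalence of the nontrivial components.

\subsection{Smoothness of the dual}
Let $k$ be arbitrary again, and assume that $\CN_m=0$, that is, $\CK_m=\D(X)$.

\begin{lemma}\label{trivial}
If $M=F\otimes\Sigma^\mu S\in\CM_L$ is a trivial module, then $t(\gamma M)$ has width $\le m+\mu_1$.
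\end{lemma}
\begin{proof}
By the Koszul complex, $M$ is as an $R$-module a finite extension of shifts of the modules $\Gamma(F\otimes\Sigma^{\rho'}U^*)\otimes\Sigma^\rho S\otimes\Sigma^\mu S$ with $\rho_1\le k$. By lemma~\ref{sod} the width of $t(\gamma M)$ is at most $(m-k)+k+\mu_1$.
\end{proof}

\begin{proposition}\label{smooth}
If $\CN_m=0$, then $\CY_L=\BY_L\cap\Dp(H_L)$ for every $L$, and this subcategory is admissible in $\Dp(H_L)$. The functors $\Phi_L$ and $\Phi_L^!$ preserve perfect complexes. For $r\ge m$ the functor $\Phi_L^!$ is fully faithful and
$$
\CY_L=\langle\Phi_L^!(\Dp(X_L)),\CR_L\rangle,
$$
where $\CR_L$ is generated by the image of $\CN_s^\natural$.
\end{proposition}
\begin{proof}
First let $L=V^*$ and put $\CY'=\BY\cap\D^b(H)$. For a trivial module $M=F\otimes\Sigma^\mu S$ with $F\in\D^b(X)$ consider the triangle
$$
\Xi^!\gamma M\to\Xi^!M\to\Xi^!\nu M.
$$
By lemmas~\ref{trivial} and~\ref{sod}, the complex $t(\gamma M)$ has finite width and components in $\D^b(X)$. By~\eqref{adj} and proposition~\ref{xi}$(iii)$, the first term lies in $\CY'$ and the last one in $\BY^\perp$. The middle terms are shifts of $\pi^!F\otimes\Sigma^\mu K^*$, and they generate $\D^b(H)$. So we get a decomposition $\D^b(H)=\langle\CZ,\CY'\rangle$ with $\CZ\subset\BY^\perp$. As $H$ is smooth and projective, $\CY'$ is admissible. By Serre duality $\BY$ is right orthogonal to $\CZ\otimes\omega_H^{-1}={}^\perp\CY'$. Therefore $\BY=\widehat{\CY'}$ and $\CY=\CY'$.

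The components of the decompositions $\langle\CZ,\CY\rangle$ and $\langle\CY,{}^\perp\CY\rangle$ are stable under tensoring with $\D^b(\Gr(k,V^*))$, in particular with $\iota_*\CO_{H_L}$. Hence their pullbacks generate semiorthogonal decompositions of $\Dp(H_L)$. Since $\BY_L$ is the preimage of $\BY$ under $\iota_*$, it is generated by $\iota^*\CY$. This gives the first claim for all $L$, and shows that the right projection onto $\BY_L$ preserves perfect complexes. The second claim now follows from~\eqref{psi}. For $r\ge m$ we have $\BC_L=\D(X_L)$, so the last claim follows from theorem~\ref{main} and corollary~\ref{kernel}.
\end{proof}

This proves theorem~\ref{A}$(ii)$.

\subsection{Duality}\label{dual}
\begin{proof}[Proof of theorem~\ref{A}$(iii)$]
Let $\BB\subset\BY$ be the right orthogonal to $\CN^\natural_k$. By proposition~\ref{xi} for $L=V^*$, the functor $\Xi$ identifies $\BB$ with the category of all $M\in\CM^\CA_{V^*}$ such that $t(M)$ has width $\le N-k$ and $M_\lambda\in\hA^\perp$ for $\lambda\ne\varnothing$.

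For such a module $M_\varnothing=t(M)_\varnothing$ lies in $\hA$. The fiber of the projection of $M$ onto the trivial module $M_\varnothing$ lies in $\CM_{V^*}^\perp$, so $M\cong\gamma M_\varnothing$. Conversely, regard $A\in\hA$ as a trivial module in degree $0$. Then $(\gamma A)_\varnothing=A$, the other components of $\gamma A$ lie in $\hA^\perp$, and $t(\gamma A)$ has width $\le N-k$ by lemma~\ref{trivial}. Thus $A\mapsto\Xi^!\gamma A$ is an equivalence $\hA\cong\BB$. As in the proof of proposition~\ref{smooth}, it takes $\CA$ into $\CY$. Let $\CB$ be the image of $\CA$. It is saturated, hence admissible, and $\BB=\widehat\CB$.

Now apply theorem~\ref{main} over $B=\Gr(k,V)$. Take $Z=X\times B$ and the subcategory $\CA\boxtimes\D^b(B)$, and let $L$ be the annihilator of the tautological bundle of $B$. Then $r=N-k$ and $s=k$. The category $\CK_r$ for $Z$ is localizing and contains all external tensor products, so it equals $\D(Z)$. The section $X_L$ is the graph of $X\to B$. Hence $\BC_L=\D(X)$.

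On the other side, $H_L\subset H\times B$ is the universal zero locus for the morphism $H\to\Gr(k,V^*)$. An object $G\in\D(H_L)$ lies in $\BC_L^\natural$ if and only if the pushforward of $G\otimes F$ to $H$ lies in $\BB$ for all $F\in\D^b(B)$. So the compact objects of $\BC_L^\natural$ form the dual of $H$ with respect to $\CB$. The $B$-linear functor $\Phi_L$ identifies this dual with $\D^b(X)$.
\end{proof}

\subsection{Fiber products}
Consider two smooth projective varieties $X_a\to\Gr(k,V)$, $a=1,2$, with admissible subcategories $\CA_a$, universal zero loci $H_a$ and duals $\CY_a$. Write $\CY_1\otimes_{\Gr(k,V^*)}\CY_2$ for the quotient of $\Dp(H_1\times_{\Gr(k,V^*)}H_2)$ by ${}^\perp\CA_1\boxtimes\D^b(H_2)$ and $\D^b(H_1)\boxtimes{}^\perp\CA_2$.

Following the use of joins in \cite{KP}, we apply theorem~\ref{main} to
$$
Z=X_1\times X_2,\qquad E=U_1\oplus U_2\subset(V\oplus V)\otimes\CO_Z,\qquad\CA=\CA_1\boxtimes\CA_2.
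$$
Let $\CN$ and $\CN^\natural$ be the categories of definition~\ref{defN} for these data and $r=s=N$. They do not depend on the relative position of $X_1$ and $X_2$.

\begin{corollary}\label{nonlinear}
There is an equivalence
$$
\Dp(X_1\times_{\Gr(k,V)}X_2)/\CN\;\cong\;(\CY_1\otimes_{\Gr(k,V^*)}\CY_2)/\CN^\natural.
$$
If $\CN_{m_a}=0$ for $(X_a,\CA_a)$ and $m_1+m_2\le N$, then $\CN$ restricts to zero on the fiber product.
\end{corollary}
\begin{proof}
Let $L\subset V^*\oplus V^*$ be the antidiagonal, so that $L^\perp$ is the diagonal. Put $J=\Gr_Z(k,E)$. The section $J_L$ lies in the open subset $J^\circ$ of graphs of isomorphisms $U_1\cong U_2$. It is cut out there by the condition that the isomorphism commutes with the embeddings into $V$. Hence $J_L=X_1\times_{\Gr(k,V)}X_2$. The zero locus of $K\to U_1^*\oplus U_2^*$ on $Z\times\Gr(k,L)$ is $H_1\times_{\Gr(k,V^*)}H_2$. So the first claim is theorem~\ref{main}.

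For the second claim let $F_a\in\D(X_a)$ and $M=R\otimes(F_1\boxtimes F_2)=\Gamma F_1\boxtimes\Gamma F_2$. Then $\gamma M=\gamma\Gamma F_1\boxtimes\gamma\Gamma F_2$. So $t(\gamma M)$ has width $\le m_1+m_2-2k$, and $j^*\nu M$ vanishes on $J^\circ$. Passing to colimits, we get the same for $M=R\otimes F'$ with any $F'\in\D(Z)$.

Now let $F\in\D(J_L)$. By lemmas~\ref{sat} and~\ref{cells}, the $R$-module $\Gamma F$ is a finite extension of modules $R\otimes F'\otimes\Sigma^\rho S$ with $\rho_1\le k$. Hence $t(\gamma\Gamma F)$ has width $\le m_1+m_2-k\le N-k$. The object $j^*\nu\Gamma F$ lives on $J_L\subset J^\circ$, so it is zero. Thus $\BC_L=\D(J_L)$.
\end{proof}

\section{Lefschetz decompositions}

Order the Young diagrams by comparing first $\lambda_k$, then $\lambda_{k-1}$, and so on. This total order $\prec$ refines inclusion.

\begin{definition}\label{defLef}
A {\sf Lefschetz decomposition} of $\D^b(X)$ with respect to $U$ is a family of admissible subcategories $\CA_\lambda$, almost all zero, such that
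\begin{itemize}
\item $\CA_\lambda\subset\CA_\mu$ whenever $\mu\subset\lambda$;
\item the functor $A\mapsto A\otimes\Sigma^\lambda U$ is fully faithful on $\CA_\lambda$;
\item the images $\CE_\lambda=\CA_\lambda\otimes\Sigma^\lambda U$ generate $\D^b(X)$, and $\RHom(\CE_\lambda,\CE_\mu)=0$ for $\lambda\prec\mu$.
\end{itemize}
\end{definition}

For $k=1$ this is a dual Lefschetz decomposition in the sense of \cite{K1}. Let $\CT_a$ be generated by the $\CE_\lambda$ with $\lambda_k\ge a$. Then ${}^\perp\CT_a$ is generated by the $\CE_\lambda$ with $\lambda_k<a$. As in theorem~\ref{B} we take $\CA={}^\perp\CT_k$, so $\CA^\perp=\CT_k$.

By~\eqref{weyl} every summand $\Sigma^\tau U$ of $\Sigma^\lambda U\otimes\Sigma^\mu U^*$ satisfies
\begin{equation}\label{tau}
\tau_a\le\lambda_a-\mu_k\ \text{ for all }a,\qquad\lambda_k-\mu_1\le\tau_k\le\lambda_1-\mu_1.
\end{equation}
If $\tau_k\ge0$, then $\tau\subset\lambda$, and so $\CA_\lambda\otimes\Sigma^\tau U\subset\CE_\tau$. We first compute the canonical resolutions.

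\begin{lemma}\label{explicit}
Let $F\in\CE_\lambda$. Then $(\nu\Gamma F)_\mu=0$ unless $\mu_k\le\lambda_k-k$ and $\mu_1\le\lambda_1-k$. Moreover, $F\in\CK_{k+\lambda_1}$.
\end{lemma}
\begin{proof}
Write $F=A\otimes\Sigma^\lambda U$. Then $\Gamma F=A\otimes M$, where $M=\Sigma^\lambda U\otimes\Sym(S\otimes U^*)$ is associated with a representation of $\GL_k\times\GL(S)$. Let $M'\subset M$ be the sum of its isotypic components of type $\Sigma^\tau U$ with $\tau_k<k$. It is an $R$-submodule, since tensoring with $U^*$ does not increase $\tau_k$. Put $M''=M/M'$. The components of $A\otimes M''$ lie in $\CT_k=\CA^\perp$.

The Koszul complex computing $t(M')$ is associated with a complex of representations, so it is isomorphic to its cohomology. Its terms involve only bundles $\Sigma^\tau U$ with $\tau_k<k$ and $\tau_a\le\lambda_a$. On the other hand, $t(M')$ is the fiber of $\Sigma^\lambda U\to t(M'')$. The Koszul complex computing $t(M'')$ involves only $\tau_k\ge0$, because $\Lambda^\bullet(S\otimes U^*)$ is a sum of bundles $\Sigma^\rho U^*$ with $\rho_1\le k$. So the cohomology of $t(M')$ involves only $\tau\subset\lambda$ with $0\le\tau_k<k$. Hence the components of $t(A\otimes M')$ lie in $\CA$.

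It follows that $\gamma\Gamma F=A\otimes M'$ and $\nu\Gamma F=A\otimes M''$. The first claim is now~\eqref{tau} with $\tau_k\ge k$. In particular $M''$ has only finitely many nonzero components, so $j^*M''=0$. Finally, $t(M'')$ has width $\le\lambda_1$, and hence so does $t(M')$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{B}]
By lemma~\ref{explicit} we have $\CN_m=0$, so proposition~\ref{smooth} applies.

\smallskip
{\em The decomposition of $X_L$.} The functor $i^!$ differs from $i^*$ by a line bundle and a shift. Let $F\in\CE_\lambda$ and $F'\in\CE_\rho$, with $\lambda\preceq\rho$ and $\lambda_k\ge r$. By the Koszul resolution, the cone of $\RHom(F,F')\to\RHom(i^!F,i^!F')$ is built from the complexes
$$
\RHom(F\otimes\Sigma^\mu U^*,F'),\qquad\mu\ne\varnothing,\quad\mu_1\le r.
$$
By~\eqref{tau} the object $F\otimes\Sigma^\mu U^*$ is a sum of objects of $\CE_\tau$ with $\tau\subsetneq\lambda$. So these complexes vanish. Hence $i^!$ is fully faithful on each $\CE_\lambda$ with $\lambda_k\ge r$, and the images are semiorthogonal. They are saturated, hence admissible. We get the first decomposition, with
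$$
\CC_L=\{F\in\Dp(X_L)\mid i_*F\in{}^\perp\CT_r\}.
$$

\smallskip
{\em The image of $\Phi_L$.} Let $G\in\CY_L$. By proposition~\ref{xi} and lemma~\ref{cells}, the object $i_*\Phi_LG$ is a finite extension of objects $A\otimes\Sigma^\mu U$ with $A\in\CA$ and $\mu_1\le r-k$. For such $\mu$ we have $\CT_r\otimes\Sigma^\mu U^*\subset\CT_k=\CA^\perp$ by~\eqref{tau}. Hence $\Phi_L(\CY_L)\subset\CC_L$.

\smallskip
{\em Full faithfulness of $\Phi_L^!$ on $\CC_L$.} Let $F\in\CC_L$ and $T=\nu\Gamma F\in\CM_L$. The complex $t(\gamma\Gamma F)$ has finite width, so $\Phi_L^!F=\Xi^!\gamma\Gamma F$ by~\eqref{adj}. The complex $t(\Gamma F)=i_*F$ has width $\le0\le r-k$, so $\Psi_L\Xi^!\Gamma F\cong j^*\Gamma F\cong F$ by proposition~\ref{xi}$(iv)$. Thus the counit fits into a triangle
$$
\Phi_L\Phi_L^!F\to F\to\Psi_L\Xi^!T.
$$
By lemmas~\ref{sod} and~\ref{explicit}, the module $T$ is a finite extension of trivial modules $T_\mu\otimes\Sigma^\mu S$ with $\mu_k<r-k$. The relative dualizing complex of $\pi:H_L\to X$ is a shift of $(\det K)^{r-k}\otimes(\det U)^{-k}$. By proposition~\ref{xi}$(ii)$ and~\eqref{psi}, the object $\Psi_L\Xi^!(T_\mu\otimes\Sigma^\mu S)$ is therefore a shift of
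$$
i^*T_\mu\otimes(\det U)^{-k}\otimes H^\bullet(\Gr(k,L),\Sigma^\kappa K^*),\qquad\kappa_a=\mu_a-(r-k).
$$
Since $k-r\le\kappa_k<0$, it vanishes by lemma~\ref{kap}$(i)$. So $\Phi_L\Phi^!_LF\cong F$.

We have shown that $\Phi_L:\CY_L\to\CC_L$ has a fully faithful right adjoint. Hence
$$
\CY_L=\langle\Phi_L^!(\CC_L),\CR_L\rangle,\qquad\CR_L=\CY_L\cap\Ker\Phi_L.
$$

\smallskip
{\em The complement.} The category $\CR_L$ is right admissible in $\Dp(H_L)$. So it is a semiorthogonal component of $\Dp(H_L)\cap\Ker\Psi_L$, which is the left orthogonal to $q_*\pr^!\Dp(X_L)$. We apply the Quot formula \cite{J} to the complex $[U\to L^*]$ of rank $r-k$. It says that $\Dp(H_L)$ has a semiorthogonal decomposition into $\binom{r-k}{n}$ copies of $\Dp(X_L^{(k-n)})$, $0\le n\le k$. The copy with $n=0$ is embedded by the incidence correspondence, that is, by $q_*\pr^*$ up to a line bundle on $H_L$. After a twist of the decomposition this copy is $q_*\pr^!\Dp(X_L)$. So its left orthogonal is glued from the copies with $n\ge1$.

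If $k=1$ or $r\ge m$, then ${}^\perp\CT_r\subset\CK_r$ by lemma~\ref{explicit}. Hence the image of $\Phi_L$ lies in $\BC_L$, and corollary~\ref{kernel} gives the last claim.
\end{proof}

\section{Examples}

\subsection{Decompositions that restrict to hyperplane sections}\label{restricts}
Let $k=1$ and $\D^b(X)=\langle\CA,\CE_1,\dots,\CE_n\rangle$. Restriction to a hyperplane section is fully faithful on each $\CE_a$, with semiorthogonal images, if and only if
\begin{equation}\label{res}
\RHom(\CE_b(1),\CE_a)=0\qquad\text{for all }b\ge a.
\end{equation}
Under this condition $\mathsf R_\CA(\CE_a(-1))\subset\langle\CE_1,\dots,\CE_{a-1}\rangle$, so $\CN_{n+1}=0$ by proposition~\ref{rec}. Thus the nontrivial parts of the hyperplane sections form a smooth and proper category $\CY$ over $\PP(V^*)$. Its linear sections contain the categories $\Dp(X_L)$ for all $L$ with $\dim L>n$. If $n\le N-2$, the dual of $\CY$ is $\D^b(X)$. No relation between the $\CE_a$ beyond~\eqref{res} is needed.

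\subsection{A quotient that does not split}\label{nosplit}
Let $X=\PP^1\times\PP^1\times\PP^1$, embedded by $\CO(1,2,1)$. Let $\CE_1$ and $\CE_2$ be generated by $\CO$ and $\CO(1,-1,1)$, and let $\CA$ be their right orthogonal. The line bundles of degrees $(-1,1,-1)$, $(-2,-1,-2)$ and $(-1,-2,-1)$ are acyclic. So the pair is exceptional and~\eqref{res} holds. However, $\CO(0,-3,0)$ is not acyclic. Hence
$$
\CN_2=\langle\CO\rangle,\qquad\CN_3=0,
$$
and all three parts of theorem~\ref{A} apply.

For a general pencil $L$ the section $X_L$ is a smooth curve of genus $3$. The common category in theorem~\ref{A}$(i)$ is $\D^b(X_L)/\CO$. It is nonzero, because the curve carries an acyclic line bundle. The category $\D^b(X_L)$ has no nontrivial semiorthogonal decompositions \cite{Ok}. So this quotient does not come from a semiorthogonal decomposition. In particular, $\CA$ is not the first component of any Lefschetz decomposition.

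\subsection{Complete intersections in Grassmannians}
Let $X\subset\Gr(k,V)$ be a smooth complete intersection of hypersurfaces whose degrees add up to $d\le N-k$. Consider the bundles $\Sigma^\lambda U$ with $\lambda_1\le N-k-d$. By the Koszul resolution, $\RHom_X(\Sigma^\lambda U,\Sigma^\mu U)$ is built from the complexes $\RHom_{\Gr}(\Sigma^\lambda U,\Sigma^\mu U\otimes(\det U)^e)$ with $0\le e\le d$. By lemma~\ref{kap}$(iii)$ these bundles form an exceptional collection on $X$.

Put $\CA_\lambda=\langle\CO_X\rangle$ for $0<\lambda_1\le N-k-d$, and $\CA_\lambda=0$ for larger $\lambda_1$. Let $\CA_\varnothing$ be the left orthogonal to the members of the collection with $\lambda\ne\varnothing$. This is a Lefschetz decomposition with respect to $U$. For $k\le r\le N-k-d$, theorem~\ref{B} gives $\binom{N-d-r}{k}$ exceptional bundles on $X_L=X\cap\Gr(k,L^\perp)$. It embeds their orthogonal into the restriction to $\Gr(k,L)$ of one smooth and proper category $\CY$, which is the same for all $L$ and $r$.

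\subsection{Grassmann bundles}
In the setting of section~4 take $\CA=\D^b(Z)$, and let $e$ be the rank of $E$. Then $\gamma$ is the identity and $\CY_L=\Dp(H_L)$. So the dual of $\Gr_Z(k,E)$ is $\Gr_Z(k,E^\perp)$. By lemma~\ref{sat} we have $\CN_r=0$ for $r\ge e$. By definition $\CN^\natural_{N-r}=0$ for $r\le e$. So theorem~\ref{main} embeds $\D(X_L)$ into $\D(H_L)$ for $r\ge e$, and $\D(H_L)$ into $\D(X_L)$ for $r\le e$. For $k=1$ this is the duality of projective bundles \cite[\S8]{K1}. For general $k$ it is the leading term of the Quot formula \cite{J,To}.

\begin{thebibliography}{BDFIK}

\bibitem[BDFIK]{BDFIK} M.~Ballard, D.~Deliu, D.~Favero, M.~U.~Isik, L.~Katzarkov, {\em Homological projective duality via variation of geometric invariant theory quotients}, J. Eur. Math. Soc. {\bf 19} (2017), 1127--1158.

\bibitem[BK]{BK} A.~Bondal, M.~Kapranov, {\em Representable functors, Serre functors, and mutations}, Math. USSR-Izv. {\bf 35} (1990), 519--541.

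\bibitem[BV]{BV} A.~Bondal, M.~Van den Bergh, {\em Generators and representability of functors in commutative and noncommutative geometry}, Mosc. Math. J. {\bf 3} (2003), 1--36.

\bibitem[DS]{DS} W.~Donovan, E.~Segal, {\em Window shifts, flop equivalences and Grassmannian twists}, Compos. Math. {\bf 150} (2014), 942--978.

\bibitem[J]{J} Q.~Jiang, {\em Derived categories of derived Grassmannians}, arXiv:2307.02456.

\bibitem[JLX]{JLX} Q.~Jiang, N.~C.~Leung, Y.~Xie, {\em Categorical Pl\"ucker formula and homological projective duality}, J. Eur. Math. Soc. {\bf 23} (2021), 1859--1898.

\bibitem[Ka]{Ka} M.~Kapranov, {\em On the derived categories of coherent sheaves on some homogeneous spaces}, Invent. Math. {\bf 92} (1988), 479--508.

\bibitem[K1]{K1} A.~Kuznetsov, {\em Homological projective duality}, Publ. Math. IH\'ES {\bf 105} (2007), 157--220.

\bibitem[K2]{K2} A.~Kuznetsov, {\em Lefschetz decompositions and categorical resolutions of singularities}, Selecta Math. {\bf 13} (2008), 661--696.

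\bibitem[KP]{KP} A.~Kuznetsov, A.~Perry, {\em Categorical joins}, J. Amer. Math. Soc. {\bf 34} (2021), 505--564.

\bibitem[MR]{MR} I.~Mirkovi\'c, S.~Riche, {\em Linear Koszul duality II: coherent sheaves on perfect sheaves}, J. Lond. Math. Soc. {\bf 93} (2016), 1--24; arXiv:1301.3924.

\bibitem[N]{N} A.~Neeman, {\em The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. {\bf 25} (1992), 547--566.

\bibitem[Ok]{Ok} S.~Okawa, {\em Semi-orthogonal decomposability of the derived category of a curve}, Adv. Math. {\bf 228} (2011), 2869--2873.

\bibitem[Or]{Or} D.~Orlov, {\em Derived categories of coherent sheaves and triangulated categories of singularities}, in: Algebra, Arithmetic, and Geometry, Vol.~II, Progr. Math. {\bf 270}, 2009, 503--531.

\bibitem[P]{P} A.~Perry, {\em Noncommutative homological projective duality}, Adv. Math. {\bf 350} (2019), 877--972.

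\bibitem[R]{R} J.~V.~Rennemo, {\em The fundamental theorem of homological projective duality via variation of GIT stability}, arXiv:1705.01437.

\bibitem[Th]{Th} R.~P.~Thomas, {\em Notes on HPD}, arXiv:1512.08985.

\bibitem[To]{To} Y.~Toda, {\em Derived categories of Quot schemes of locally free quotients via categorified Hall products}, Math. Res. Lett. {\bf 30} (2023), 239--265.

\end{thebibliography}

\end{document}
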